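\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\providecommand{\R}{\mathbb{R}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\teps}{\tilde\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\oin}{\omega^{\mathrm{in}}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The Magnus effect as an inviscid limit of the Navier-Stokes equations with a spinning rigid body}
\author{Claude}
\date{Autonomous unpublished manuscript}
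\maketitle

\begin{abstract}
A small body with circulation in a planar perfect fluid moves like a massive point vortex, deflected by the Kutta-Joukowski force. When he extended Kato's criterion to moving bodies, Sueur pointed out that the Navier-Stokes equations might miss this dynamics. We prove that they produce it, for a spinning disc, without any Kato type condition. The disc has radius $\eps$, a fixed mass and a fixed circulation. It moves freely in a fluid of viscosity $\nu$, with the no-slip condition. If $\nu^N\leq\eps\leq\nu^\beta$ with $\beta>3/4$, the fluid and the disc converge to a solution of the massive vortex-wave system: the limiting force is the Magnus lift, and there is no drag. The time interval is arbitrary, and the initial vorticity is any bounded function with compact support away from the disc. The Reynolds number of the rotation tends to infinity, and that of the translation is allowed to do so too.
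\end{abstract}

\section{Introduction}

A spinning body which travels through a slightly viscous fluid is pushed sideways. The classical explanation of this Magnus effect has two steps. Viscosity ties the circulation of the fluid to the spin, through the no-slip condition. The fluid is then regarded as perfect, and the circulation yields the Kutta-Joukowski lift. The second step is an inviscid limit at a no-slip wall, and such limits are not understood in general. In this paper we justify it for a small disc which moves freely in the plane. We begin with the known results.

\subsection{A short review of the inviscid limit with the no-slip condition.}

Kato \cite{Kato} proved that the Navier-Stokes solutions converge in energy to a smooth Euler solution exactly when the dissipation in a strip of width $O(\nu)$ along the wall tends to zero. Sueur \cite{Sueur} proved the same for a fluid with a free rigid body; see \cite{BNR} for a recent compressible version. These theorems are conditional. Leaving aside symmetric flows and slip conditions \cite{PS}, the main unconditional ones are of two kinds.

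Those of the first kind hold for a short time and require analyticity near the wall \cite{SC,Maekawa,BNNT,NNdisk}. Those of the second kind concern small obstacles. Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL} obtained the Euler flow of the whole space when the size $\eps$ of the obstacle is at most a small multiple of $\nu$. Recent extensions are \cite{You,HS}. In these works the obstacle leaves no trace on the limit flow. This is also the case for a small moving body at fixed viscosity and bounded energy \cite{LT,HI}, and a small heavy body is then not accelerated by the fluid \cite{BN}.

Point vortices have been obtained as inviscid limits in the whole plane \cite{Gallay,NNvw}. There the vortices have no mass and there is no wall.

\subsection{The case of a small spinning disc.}

The disc has radius $\eps$, mass $m$ and moment of inertia $j\eps^2$, with $m,j>0$ fixed. Its center of mass is its center $h(t)$, and its angular velocity is $\varpi(t)$. The fluid has density $1$, and $g\in\R^2$ is the gravity. With $x^\perp:=(-x_2,x_1)$, the equations are
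\begin{gather}
\label{NS1}
\partial_tU+U\cdot\nabla U+\nabla p=\nu\Delta U+g,\quad \div U=0\quad\text{for }|x-h|>\eps,\\
U=h'+\varpi\,(x-h)^\perp\quad\text{for }|x-h|=\eps,\\
\label{NS3}
mh''=mg+\int_{|x-h|=\eps}\Sigma n\,ds,\qquad
j\eps^2\varpi'=\int_{|x-h|=\eps}(x-h)^\perp\cdot\Sigma n\,ds .
\end{gather}
Here $\Sigma:=-p\,Id+2\nu D(U)$ is the stress tensor and $n$ points into the fluid.

We fix $\gamma\neq0$, $\ell_0\in\R^2$ and $w_0\in L^\infty(\R^2)$ with compact support in $\R^2\setminus\{0\}$. The initial data are
\begin{equation}
\label{data}
h(0)=0,\quad h'(0)=\ell_0,\quad \varpi(0)=\frac{\gamma}{2\pi\eps^2},\quad U|_{t=0}=U_0 .
\end{equation}
Here $U_0$ is the divergence free field which vanishes at infinity, has vorticity $w_0$, has circulation $\gamma$ around the disc, and satisfies $U_0\cdot n=\ell_0\cdot n$ on its boundary. These are the usual data for the Euler equations. The spin matches the circulation, but $U_0$ slips along the disc at a speed of order one. No boundary layer is prepared.

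Let $K(x):=x^\perp/(2\pi|x|^2)$. For a perfect fluid and $g=0$, Glass, Lacave and Sueur \cite{GLS} showed that the limit $\eps\to0$ is described by
\begin{gather}
\label{VW1}
\partial_tw+\div\big((K*w+\gamma K(\cdot-h))\,w\big)=0,\qquad w|_{t=0}=w_0,\\
\label{VW2}
mh''=mg+\gamma\big(h'-(K*w)(h)\big)^\perp,\qquad h(0)=0,\quad h'(0)=\ell_0 .
\end{gather}
By a weak solution on $[0,T]$ we mean a weak-$*$ continuous $w\in L^\infty(0,T;L^1\cap L^\infty)$ satisfying \eqref{VW1} in the sense of distributions, together with $h\in C^2([0,T])$ satisfying \eqref{VW2}.

In \cite[Section 3]{Sueur}, Sueur observed that this dynamics could be lost when one starts from the Navier-Stokes equations, even under Kato's condition. Our purpose is to show that the solutions of \eqref{NS1}-\eqref{data} do converge to a solution of \eqref{VW1}-\eqref{VW2}, with no assumption on the dissipation. The precise statement is Theorem \ref{Main}.

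\section{Change of variables}

A reflection and a change of the unit of time reduce matters to $\gamma=2\pi$. We assume this from now on, except in Section \ref{Statement}.

\subsection{The frame of the disc}

We set
\[
u(t,x):=\eps\,U(\eps^2t,h(\eps^2t)+\eps x),\quad \ell(t):=\eps h'(\eps^2t),\quad \Omega(t):=\eps^2\varpi(\eps^2t).
\]
The viscosity is still $\nu$. The fluid occupies $\F:=\{r>1\}$, where $(r,\theta)$ are polar coordinates. The mass is $m/\eps^2$, the moment of inertia is $j/\eps^2$, and the gravity is $\eps^3g$. We have $\Omega(0)=1$, the initial vorticity is $\oin(x):=\eps^2w_0(\eps x)$, and the time interval $[0,T]$ becomes $[0,T/\eps^2]$.

We extend $u$ by $\ell+\Omega x^\perp$ in the disc. Let $H:=x^\perp/r^2$ in $\F$ and $H:=x^\perp$ in the disc. Let $\mathcal H$ be the space of divergence free fields in $L^2(\R^2)$ which are rigid in the disc. Our initial velocity is in $\zeta H+\mathcal H$ for some $\zeta\in\R$. We use the standard Cauchy theory.

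\begin{Theorem}
\label{Cauchy}
Let $\nu,\eps>0$. For each initial velocity in $\zeta H+\mathcal H$ there is a unique weak solution with
\[
u-\zeta H\in C([0,\infty);\mathcal H)\cap L^2_{loc}([0,\infty);H^1(\R^2)).
\]
It depends continuously on the data, in $\mathcal H$ and locally uniformly in time, and it is smooth for $t>0$. If $u(0)-\zeta H\in H^1(\R^2)$, then
\[
u-\zeta H\in C([0,\infty);H^1(\R^2))\cap L^2_{loc}([0,\infty);H^2(\F)).
\]
\end{Theorem}

For $\zeta=0$ we refer to \cite{TT}. The field $H$ is bounded, $\nabla H\in L^2\cap L^\infty$, and $H$ solves the steady equations in $\F$. Hence $\zeta\neq0$ only adds a constant torque and linear terms of lower order; see also \cite{FH}.

\subsection{The vorticity formulation}

We identify $\R^2$ with $\mathbb C$. A real function on $\F$ is expanded as $f=\sum_n f_n(r)e^{in\theta}$, and is extended by zero when we form $K*f$. For $n\geq1$ we set
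\[
\M_n(f):=\int_1^\infty f_n\,r^{1-n}\,dr,\qquad\text{so that}\quad
\overline{K*f}\,(z)=i\sum_{n\geq1}\M_n(f)z^{n-1}\ \text{ for }|z|<1 .
\]
We also set
\[
\varkappa:=\frac{2\pi\eps^2}{m-\pi\eps^2},\qquad J(f):=\int_1^\infty f_1\,r^2dr,\qquad
\M_1^*:=\M_1+\varkappa J,
\]
and $\M_n^*:=\M_n$ for $n\geq2$.

\begin{Proposition}
\label{Vort}
Assume that $u(0)-\zeta H\in H^1(\R^2)$ and that $\omega:=\curl u|_\F$ satisfies $r^3\omega(0)\in L^2$. Then $r^3\omega\in C([0,\infty);L^2)$, and in $\F$
\begin{equation}
\label{vorticity}
\partial_t\omega+b\cdot\nabla\omega=\nu\Delta\omega,\qquad b:=u-\ell=\Omega H+v,\qquad v:=K*\omega-\ell .
\end{equation}
The field $v$ vanishes on the closed disc. With $P:=-i\bar\ell$, we have
\begin{gather}
\label{noslip}
\M_1(\omega)=P,\qquad \M_n(\omega)=0\quad\text{for }n\geq2,\\
\label{torque}
\Omega'=\nu\,\partial_r\omega_0|_{r=1}=2\pi j^{-1}\eps^2\nu\,(\omega_0|_{r=1}-2\Omega),\\
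\label{force}
P'=-\varkappa\nu\,(\omega_1-\partial_r\omega_1)|_{r=1}-i\eps^3\bar g .
\end{gather}
\end{Proposition}

These identities are classical in substance \cite{QV,Lighthill}. They are derived in the Appendix, as are the following inequalities.

\begin{Lemma}
\label{Elem}
Norms are taken on $\F$ unless otherwise stated.
\begin{enumerate}
\item For $0<\eta<1$, $\ \|r^{\eta-1}f\|_{L^2}\leq C_\eta\|f\|_{L^2}^\eta\|\nabla f\|_{L^2}^{1-\eta}$.
\item For every $n$, $\ |K*(f(r)e^{in\theta})|\leq Cr^{-1}\int_1^\infty|f(r')|\,r'dr'$ in $\F$.
\item If $f_0=0$, then $\|K*f\|^2_{L^2(\R^2)}\leq C\|(r-1)f\|_{L^2}^2+C\sum_{n\geq1}|\M_n(f)|^2$. Here $f$ may contain a vortex sheet on the unit circle.
\item $\sup_{1<r<2}\|\nabla K*f(r,\cdot)\|_{L^2(d\theta)}\leq C\|f\|_{H^1(1<r<3)}+C\int_\F|f|\,r^{-2}dx$.
\end{enumerate}
\end{Lemma}

\section{Statement of the main result}
\label{Statement}

\begin{Theorem}
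\label{Main}
Let $m,j,g,\gamma,\ell_0,w_0$ be as above. Let $T>0$ and $3/4<\beta<1<N$. Consider a sequence of viscosities $\nu\to0$ and of radii $\eps$ such that
\begin{equation}
\label{range}
\nu^N\leq\eps\leq\nu^\beta ,
\end{equation}
and let $(U^\nu,h^\nu,\varpi^\nu)$ be the solution of \eqref{NS1}-\eqref{data}. Then there is a weak solution $(w,h)$ of \eqref{VW1}-\eqref{VW2} on $[0,T]$ such that, along a subsequence,
\[
h^\nu\to h\ \text{ in }C^1([0,T]),\qquad 2\pi\eps^2\varpi^\nu\to\gamma\ \text{ in }C([0,T]),
\]
and, for every $R>0$,
\[
\sup_{0\leq t\leq T}\int_{\eps<|x-h^\nu(t)|<R}\big|U^\nu-\gamma K(x-h^\nu)-K*w\big|^2dx\to0 .
\]
\end{Theorem}

The whole sequence converges when the limit system has only one solution. This is so for $g=0$, by a theorem of Lacave and Miot \cite{LM}. It is also so for $w_0=0$, where the proof gives $w=0$ and
\[
h'(t)=\frac m\gamma\,g^\perp+e^{i\gamma t/m}\Big(\ell_0-\frac m\gamma\,g^\perp\Big).
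\]
In this case the disc describes a circle, or drifts horizontally along a trochoid instead of falling. We add some comments.

The Reynolds number $|\gamma|/\nu$ of the rotation tends to infinity. The Reynolds number of the translation is of order $\eps/\nu$, and it may be as large as $\nu^{\beta-1}$. The boundary layer is much thinner than the disc, and it has to be controlled during about $\eps^{-2}$ revolutions. The theorem cannot be reached through Kato's criterion: for the circular flow $\gamma K$ alone, the dissipation in a strip of width $\nu$ is of order $\nu\eps^{-3}\min(\nu,\eps)$, which tends to infinity.

The proof rests on the stability of the flow $H$. Close to the wall it looks like a Couette flow, and we use a property of the Airy function due to Romanov \cite{Romanov}. The idea of splitting the vorticity into a part with a dissipative boundary condition and a wall layer is taken from the work of Chen, Li, Wei and Zhang \cite{CLWZ} on the Couette flow in a channel. At small Reynolds number, the stability of $H$ was studied by Maekawa \cite{MaekawaDisk}. The steady layer of Section \ref{Steady} goes back to the formal analysis of Glauert \cite{Glauert} and Moore \cite{Moore}; for rigorous results on steady flows around a rotating disc see \cite{HW,GHM}.

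In our problem the wall layer is forced at all times, and the flow is not a small perturbation of $H$ far from the disc. We deal with the first point by removing a slowly modulated steady layer, which leaves an error that is square integrable in time. We deal with the second by keeping the full transport term in the enstrophy estimate. The lift comes out of the exact identity \eqref{KJ}.

The theorem says nothing about a body of fixed size, or about a body which is not a disc. We do not expect the exponent $3/4$ to be optimal. The Reynolds number of the boundary layer is of order $\eps\nu^{-1/2}$, which suggests that $\beta>1/2$ is the natural condition, but we have not proved this.

\section{Beginning of the proof of Theorem \ref{Main}}

The normalization $\gamma=2\pi$ preserves \eqref{range} after a slight change of $\beta$ and $N$. Throughout, $\nu$ is small, and $A\lesssim B$ means $A\leq CB$ with $C$ depending only on the data of the theorem. The letter $c$ denotes small positive constants of the same kind. We set
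\[
L:=\partial_t+r^{-2}\partial_\theta-\nu\Delta,\qquad b':=b-H=(\Omega-1)H+v .
\]

\subsection{An ordinary differential equation}

Let $s:=\log r$, $n\geq1$ and $\Re\lambda\geq0$. After a Laplace transform in time, $L$ acts on the mode $n$ as $\nu r^{-2}(-\partial_s^2+q)$, where
\[
q(s):=n^2+\nu^{-1}(in+\lambda e^{2s}).
\]
We set $k_0:=(n/\nu)^{1/3}$, $\rho(s):=(|q(s)|+k_0^2)^{1/2}$, $k:=\rho(0)$, and
\[
\fa(f,\phi):=\int_0^\infty(f'\bar\phi'+qf\bar\phi)\,ds,\qquad
\|f\|_X^2:=\int_0^\infty(|f'|^2+\rho^2|f|^2)\,ds .
\]
Let $X$ be the corresponding Hilbert space, and $X_0:=\{f\in X:\ f(0)=0\}$.

\begin{Lemma}
\label{Coer}
Let $Y$ be $X$ or $X_0$, and let $\Phi$ be a bounded antilinear form on $Y$. There is a unique $f\in Y$ with $\fa(f,\cdot)=\Phi$ on $Y$. Moreover there is $c_0>0$ such that, for every bounded real $\varphi$ with $|\varphi'|\leq c_0\rho$,
\[
\|e^\varphi f\|_X\lesssim\sup\{|\Phi(e^\varphi\phi)|:\ \phi\in Y,\ \|\phi\|_X\leq1\}.
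\]
\end{Lemma}

\begin{proof}
If $\Im\lambda\geq0$, then $\Im q\geq k_0^2$, and we set $\varsigma:=1$. Otherwise $\Im q=k_0^3(1-e^{2(s-s_c)})$ for some $s_c\in\R$, and we set
\[
\varsigma(s):=\max\big(-1,\min(1,k_0(s_c-s))\big).
\]
Then $\varsigma\Im q\geq0$. Outside the interval $|s-s_c|\leq1/k_0$ we have $\varsigma\Im q=|\Im q|\gtrsim k_0^2$, and inside it $|\Im q|\lesssim k_0^2$. Poincar\'e's inequality, on the union of this interval with an adjacent one of the same length on its right, gives in both cases
\[
\|f\|_X^2\lesssim\Re\fa(f,f)+\int\varsigma\Im q\,|f|^2 .
\]
The last integral is at most
\[
|\fa(f,\varsigma f)|+k_0\|f'\|_{L^2}\|f\|_{L^2}\leq|\fa(f,\varsigma f)|+(\Re\fa(f,f))^{1/2}\|f\|_X .
\]
Hence $\|f\|_X^2\lesssim|\fa(f,f)|+|\fa(f,\varsigma f)|$, while $\|\varsigma f\|_X\lesssim\|f\|_X$. The adjoint form satisfies the same bound. This proves the lemma for $\varphi=0$. The general case follows, because $|\fa(e^{-\varphi}f,e^\varphi\phi)-\fa(f,\phi)|\lesssim c_0\|f\|_X\|\phi\|_X$.
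\end{proof}

We shall also use unbounded weights $\varphi$. These are reached by truncation.

Let $A(z):=\int_0^\infty\mathrm{Ai}(e^{i\pi/6}(z+y))\,dy$. We need the following result of Romanov \cite{Romanov}, which can be found in \cite[Section 8]{CLWZ}:
\begin{equation}
\label{Airy}
A(z)\neq0\quad\text{and}\quad\Re\frac{A'(z)}{A(z)}\leq-\frac13\qquad\text{for }\Im z\leq0 .
\end{equation}

\begin{Lemma}
\label{Profile}
There is a unique $W_\lambda\in X$ with $W_\lambda''=qW_\lambda$ and $W_\lambda(0)=1$. Uniformly in $n$ and $\lambda$, it satisfies
\begin{equation}
\label{Wbound}
|W_\lambda(s)|\lesssim e^{-c\sqrt{ks}-ck_0s},\qquad |\M_n^*(W_\lambda e^{in\theta})|\gtrsim1/k .
\end{equation}
If $n\leq2$ and $|\lambda|\leq1/4$, then $k$ is comparable to $\nu^{-1/2}$ and
\[
|W_\lambda-W_0|\lesssim|\lambda|\,e^{-c\sqrt{ks}-ck_0s}.
\]
\end{Lemma}

\begin{proof}
\emph{Upper bounds.} We have $|q'|=2|q-n^2-ik_0^3|\lesssim\rho^2+k_0^3$. Therefore $k/2\leq\rho\leq2k$ on $[0,c/k_0]$, and $\rho\geq k_0$ everywhere. Let $\varphi(s):=\int_0^s\min(\rho,k)$. Then $\varphi\geq k_0s$. Moreover $\varphi\geq ks/2$ for $s\leq c/k_0$, and $\varphi\geq\max(ck/(2k_0),k_0s)$ for $s\geq c/k_0$. It follows that
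\[
1+\varphi\gtrsim\sqrt{ks}+k_0s,\qquad k/\rho\lesssim1+ks\lesssim(1+\varphi)^2 .
\]
We look for $W_\lambda$ as the sum of an element of $X_0$ and of a cut-off function supported in $[0,c/k]$. Lemma \ref{Coer} gives existence, uniqueness and $\|e^{2c_1\varphi}W_\lambda\|_X^2\lesssim k$, for a small $c_1>0$. For $f:=e^{c_1\varphi}W_\lambda$ we deduce
\[
\sup|f|^2\leq2\int|f||f'|\lesssim\sup\big(\rho^{-1}e^{-2c_1\varphi}\big)\,\|e^{2c_1\varphi}W_\lambda\|_X^2\lesssim1 .
\]
This is the first bound in \eqref{Wbound}.

Let $n\leq2$ and $|\lambda|\leq1/4$. Then $k^2$ is comparable to $1/\nu$, and $W_0(s)=e^{-\mu s}$ with $\Re\mu\gtrsim k$. The difference $W_\lambda-W_0\in X_0$ solves the equation with source $-\lambda\nu^{-1}e^{2s}W_0$. Since $\|\rho^{-1}e^{2c_1\varphi+2s}W_0\|_{L^2}\lesssim k^{-3/2}$, we get $\|e^{2c_1\varphi}(W_\lambda-W_0)\|_X\lesssim|\lambda|k^{1/2}$, and we conclude as before.

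\emph{Lower bound.} Suppose that $k\M_n^*(W_\lambda e^{in\theta})\to0$ along a sequence of $(\nu,n,\lambda)$ with $\nu\to0$. Then $k\to\infty$ and $\varkappa\to0$. After extraction,
\[
q(0)/k^2\to\alpha,\qquad (k_0/k)^3\to\xi,\qquad n/k\to a,
\]
with $\Re\alpha\geq0$ and $|\alpha|+\xi^{2/3}=1$. Since $\lambda/\nu=-ik_0^3+O(k^2)$, we have $k^{-2}q(y/k)\to\alpha-2i\xi y$ locally uniformly. By the upper bound, $W_\lambda(y/k)$ converges along a subsequence to a function $W$ such that
\[
W''=(\alpha-2i\xi y)W,\quad W(0)=1,\quad|W|\lesssim e^{-c\sqrt y},\quad\int_0^\infty We^{-ay}dy=0 .
\]
If $\xi=0$, then $W=e^{-\sqrt\alpha y}$, and the integral is $(\sqrt\alpha+a)^{-1}\neq0$. If $\xi>0$, a dilation turns $\bar W$ into a decaying solution of $Y''=i(y+z)Y$ with $\Im z\leq0$, hence into a nonzero multiple of $A'(z+y)$. But for every $a\geq0$,
\[
\int_0^\infty e^{-ay}A'(z+y)\,dy=-A(z)+a\int_0^\infty e^{-ay}A(z+y)\,dy\neq0,
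\]
since \eqref{Airy} gives $|A(z+y)|\leq e^{-y/3}|A(z)|$ and $A(z)\neq0$. This is a contradiction.
\end{proof}

\subsection{The wall layer}

We define
\[
B_n(\lambda):=\frac{W_\lambda}{\M_n^*(W_\lambda e^{in\theta})}\quad(n\geq1),\qquad
\tilde B_n(\lambda):=\frac{B_n(\lambda)-B_n(0)}{\lambda}\quad(n=1,2).
\]
These functions of $r$ are holomorphic in $\Re\lambda>0$. Let $\bar k:=n+\nu^{-1/2}(1+|\lambda+in|^{1/2})$, so that $(1+|\lambda+in|)^{1/2}\lesssim k\lesssim\bar k$. By Lemma \ref{Profile}, both $B=B_n$ and $B=\tilde B_n$ satisfy, for $1\leq p\leq\infty$,
\begin{equation}
\label{symbol}
\|r^3B\|_{L^p(rdr)}\lesssim\bar k^{1-1/p},\qquad\|r^3(r-1)B\|_{L^2(rdr)}\lesssim(1+|\lambda+in|)^{-1/4}.
\end{equation}
For a function $d(t)$ with compact support, we write $Bd$ for the inverse Laplace transform of $B(\lambda)\hat d(\lambda)$. By the Paley-Wiener theorem, $Bd$ is causal: up to time $t$, it depends only on the values of $d$ up to time $t$. The function $(B_nd)e^{in\theta}$ is annihilated by $L$, and its moment $\M_n^*$ is $d$.

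We set $\Lambda_n:=1+\nu^{1/2}n$.

\begin{Lemma}
\label{Layer}
For $n\geq1$, let $B^{(n)}$ satisfy \eqref{symbol} and let $d_n$ have compact support. Assume that $\|d_n\|_{L^2}\leq\alpha_n/\Lambda_n$, and that $(\partial_t+in)d_n$ is the sum of a function of $L^2$ norm at most $\alpha_n\Lambda_n$ and of a measure of mass at most $\alpha_n$. Let
\[
f:=2\Re\sum_{n\geq1}(B^{(n)}d_n)e^{in\theta},\qquad \G^2:=\sum_{n\geq1}n\alpha_n^2 .
\]
Then, with Lebesgue norms on $\R\times\F$, and for $2<p<\infty$,
\[
\|r^3f\|_{L^2}\lesssim\nu^{-1/4}\G,\qquad\|r^3f\|_{L^{20/9}}\lesssim\nu^{-1}\G,\qquad\|K*f\|_{L^p}\leq C_p\,\G .
\]
Moreover $\sup_t\|r^3(r-1)f\|_{L^2(\F)}\lesssim\G$.
\end{Lemma}

\begin{proof}
We take $\lambda=i\tau$ and $\xi:=\tau+n$. We use the first assumption where $|\xi|\leq\Lambda_n^2$ and the second one where $|\xi|\geq\Lambda_n^2$. This gives
\[
\|\hat d_n\|_{L^{p'}(d\tau)}\leq C_p\alpha_n,\qquad\big\||\xi|^{3/8}\hat d_n\big\|_{L^2(d\tau)}\lesssim\alpha_n .
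\]
Hence, with norms in $(\tau,n)$,
\[
\|\bar k^{1/2}\hat d\|_{L^2}\lesssim\nu^{-1/4}\G,\qquad\|\bar k^{3/4}\hat d\|_{L^2}\lesssim\nu^{-1}\G,\qquad\|\hat d\|_{L^{p'}}\leq C_p\,\G .
\]
The last bound uses H\"older's inequality in $n$ and $p'>1$.

For $p\geq2$, the Hausdorff-Young inequality in $(t,\theta)$, followed by Minkowski's inequality in $r$, gives $\|r^3f\|_{L^p}\lesssim\|\bar k^{1/p'}\hat d\|_{L^{p'}}$. For $p=2$ this is the first estimate. For $p=20/9$ the right hand side is at most $\|\bar k^{3/4}\hat d\|_{L^2}\|\bar k^{-1/5}\|_{L^{20}}$, and $\sum_n\int\bar k^{-4}d\tau\lesssim1$.

By Lemma \ref{Elem}(2) and \eqref{symbol}, the polar components of $K*f$ are given by multipliers of size $O(1/r)$. Since $1/r\in L^p(\F)$, the third estimate follows in the same way. The last one follows from $\int(1+|\xi|)^{-1/4}|\hat d_n|\,d\tau\lesssim\alpha_n$.
\end{proof}

\subsection{A steady layer}
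\label{Steady}

The slip in the modes $1$ and $2$ does not decay in time, and we treat it separately. Let $V=(V_1,V_2)\in\mathbb C^2$, $\Omega\in[1/2,2]$ and $\mu_n(\Omega):=(n^2+in\Omega/\nu)^{1/2}$. We have $B_n(0)=c_nr^{-\mu_n(1)}$ with $|c_n|\lesssim\nu^{-1/2}$ for $n=1,2$. We set
\[
\Theta_1[V,\Omega]:=2\Re\sum_{n=1,2}V_n\,c_n\,\frac{\mu_n(1)}{\mu_n(\Omega)}\,r^{-\mu_n(\Omega)}e^{in\theta}.
\]
Then $(\Omega r^{-2}\partial_\theta-\nu\Delta)\Theta_1=0$, and $\partial_r\Theta_1|_{r=1}$ does not depend on $\Omega$. In the disc, $K*\Theta_1$ coincides with an affine field. We subtract this field from $K*\Theta_1$ and call the result $b_1$. It is divergence free and vanishes for $r=1$.

We write $\fe(r):=\nu^{-1/2}r^{-c/\sqrt\nu}$, where $c$ may decrease from line to line.

\begin{Lemma}
\label{Theta}
There is a function $\Theta_2[V,\Omega]$, quadratic in $V$ and containing only modes $|n|\leq4$, such that
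\[
(\Omega r^{-2}\partial_\theta-\nu\Delta)\Theta_2=-b_1\cdot\nabla\Theta_1,\qquad\partial_r\Theta_2|_{r=1}=0 .
\]
For $l=1,2$ we have
\[
|\Theta_l|+|\partial_\Omega\Theta_l|\lesssim|V|^l\fe,\qquad|\partial_V\Theta_l|+|\partial_V\partial_\Omega\Theta_l|\lesssim|V|^{l-1}\fe .
\]
\end{Lemma}

\begin{proof}
The bounds on $\Theta_1$ are explicit. By Lemma \ref{Elem}(2), $|b_1|\lesssim|V|r$. Then $\div b_1=0$ gives $|b_1\cdot e_r|\lesssim|V|(r-1)$. Thus $|b_1\cdot\nabla\Theta_1|\lesssim|V|^2\fe$.

For $1\leq n\leq4$ we invert $-\partial_s^2+\mu_n^2$ with the Neumann kernel
\[
(2\mu_n)^{-1}\big(e^{-\mu_n|s-s'|}+e^{-\mu_n(s+s')}\big).
\]
This gains the factor $\nu$ which is needed. The mode $0$ of $b_1\cdot\nabla\Theta_1$ is $r^{-1}\partial_r(rf)$, where $f$ is the angular mean of $\Theta_1b_1\cdot e_r$. We have $f(1)=0$ and $|f|\lesssim|V|^2\nu^{1/2}\fe$, and we take $-\nu^{-1}\int_r^\infty f$ as the mode $0$ of $\Theta_2$. A derivative in $\Omega$ only produces factors $O(1+s\nu^{-1/2})$.
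\end{proof}

\subsection{Reduction to data which do not slip}
\label{Prep}

Let $P_0:=-i\eps\bar\ell_0$ and
\[
a_1^0:=(1+\varkappa)(P_0-\M_1(\oin)),\qquad a_n^0:=-\M_n(\oin)\quad(n\geq2).
\]
The support of $\oin$ lies in $\{r\geq c/\eps\}$, so $|a_n^0|\leq(C\eps)^n$. Take $\vartheta\in C_c^\infty(-1,1)$ with $\vartheta(0)=1$, and $t_0\in(0,1]$. We set
\[
a_n^-(t):=a_n^0e^{-int}\vartheta(t/t_0),\qquad\omega^-:=2\Re\sum_{n\geq1}(B_na_n^-)e^{in\theta}.
\]
By \eqref{symbol}, $r^3\omega^-(0)\in L^2$, and $\|r^3(r-1)\omega^-(0)\|_{L^2}\to0$ as $t_0\to0$. In particular $(J-\M_1)(\omega^-(0))\to0$.

Consider the initial velocity $H+K*(\oin+\omega^-(0))$ on $\R^2$. The moments $\M_n$, $n\geq2$, of $\oin+\omega^-(0)$ vanish, so this velocity is rigid in the disc, with angular velocity $1$. It satisfies the assumptions of Proposition \ref{Vort}. The moment $\M_1$ tends to $P_0$. The original initial velocity has the same form, with $\omega^-(0)$ replaced by a vortex sheet of mean zero on the circle, and with moments $P_0,0,0,\dots$ By Lemma \ref{Elem}(3), the difference between the two tends to $0$ in $L^2(\R^2)$ as $t_0\to0$.

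Using Theorem \ref{Cauchy}, we choose $t_0$, depending on $\nu$ and $\eps$, so that the two solutions differ by at most $\eps^2$ in $C([0,T/\eps^2];L^2(\R^2))$. Such a difference does not affect the conclusions of Theorem \ref{Main}. From now on $u$ denotes the solution with the modified data. No constant below depends on $t_0$.

\subsection{Decomposition of the vorticity}

Let $\tilde\omega$ be the variational solution of
\[
L\tilde\omega=-\div(b'\omega),\qquad\nu\partial_r\tilde\omega|_{r=1}=\Omega',\qquad\tilde\omega(0)=\oin,
\]
and let $\omega^b:=\omega-\tilde\omega$. Then $L\omega^b=0$ and $\omega^b(0)=\omega^-(0)$. By \eqref{torque}, the mode $0$ of $\omega^b$ vanishes. We set $a_n:=\M_n^*(\omega^b)$ for $t\geq0$, and $a_n:=a_n^-$ for $t<0$. Then
\begin{equation}
\label{rep}
\omega^b_n=B_na_n .
\end{equation}
Indeed $\omega^b_n-\omega^-_n$ solves the homogeneous equation with zero initial data. Continue it after any given time by letting its boundary value go to zero. Its Laplace transform is then an element of $X$ solving $f''=qf$, hence a multiple of $W_\lambda$. Causality gives \eqref{rep}.

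We set $P^*:=P+\varkappa J(\omega^b)$. By \eqref{noslip},
\begin{equation}
\label{an}
a_1=P^*-\M_1(\tilde\omega),\qquad a_n=-\M_n(\tilde\omega)\quad(n\geq2).
\end{equation}
Multiplying the equation of $\omega_1^b$ by $r^2$ and integrating, we find
\[
J(\omega^b)'=-i\M_1(\omega^b)+\nu(\omega_1^b-\partial_r\omega_1^b)|_{r=1}.
\]
Together with \eqref{force} and $\partial_r\tilde\omega_1|_{r=1}=0$, this yields
\begin{equation}
\label{KJ}
(P^*)'=-i\varkappa\big(P-\M_1(\tilde\omega)\big)-\varkappa\nu\,\tilde\omega_1|_{r=1}-i\eps^3\bar g .
\end{equation}
The first term on the right is the lift.

For $n=1,2$ we define $V_n$ by $V_n'+V_n=a_n$ for $t>0$ and $V_n=0$ for $t\leq0$. For $n\geq3$ we set $V_n:=0$. Let $d_n:=a_n-V_n$, and
\[
\omega^\sharp:=\omega^b-\Theta_1[V,1],\qquad\omega^c:=\Theta_1[V,\Omega]-\Theta_1[V,1]+\Theta_2[V,\Omega].
\]
By \eqref{rep},
\begin{equation}
\label{sharp}
\omega^\sharp_n=B_nd_n+\tilde B_nV_n',
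\end{equation}
where the last term is present only for $n\leq2$, and then $V_n'=d_n1_{t>0}$.

Finally, let $\omega^e$ solve \eqref{vorticity}, with the same field $b$, with $\partial_r\omega^e|_{r=1}=0$ and with $\omega^e(0)=\oin$. Let $\omega^g:=\tilde\omega-\omega^e-\omega^c$. Writing $\Theta_l$ for $\Theta_l[V(t),\Omega(t)]$, we have
\begin{equation}
\label{decomp}
\omega=\Theta_1+\Theta_2+\omega^\sharp+\omega^e+\omega^g .
\end{equation}
Since $L\omega^\sharp=-\partial_t\Theta_1[V,1]$, Lemma \ref{Theta} gives
\begin{gather}
\label{eqg}
(\partial_t+b\cdot\nabla-\nu\Delta)\omega^g=-\partial_t\omega^c-\div F,\qquad\nu\partial_r\omega^g|_{r=1}=\Omega',\qquad\omega^g(0)=0,\\
\nonumber
F:=(v-b_1)\Theta_1+v\,\Theta_2+b'\omega^\sharp .
\end{gather}
The fields $b$, $b'$ and $F$ are tangent to the circle.

\section{Core of the proof of Theorem \ref{Main}}

We now show that, in \eqref{decomp}, only $\omega^e$ matters on the scale $1/\eps$. We use the following conventions.
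\begin{enumerate}
\item $A\lessapprox B$ means that $A\leq C_\eta\nu^{-\eta}B$ for every $\eta>0$. By \eqref{range}, $\log(1/\eps)\lessapprox1$.
\item $\sigma:=(\beta-3/4)/6$, $\ \teps:=\nu^{-\sigma}\eps$ and $\delta:=\nu^{\beta-\sigma}$. Thus $\teps\leq\delta$.
\item For $t_*\leq T/\eps^2$, we set $Q:=(0,t_*)\times\F$, we write $L^2_t$ for $L^2(0,t_*)$, and
\begin{gather*}
E(f):=\sup_{t\leq t_*}\|f\|_{L^2(\F)}+\nu^{1/2}\|\nabla f\|_{L^2(Q)},\\
\G^2:=\sum_{n\geq1}n\Big(\Lambda_n^2\|d_n\|_{L^2_t}^2+\Lambda_n^{-2}\|(\partial_t+in)d_n\|_{L^2_t}^2+\Lambda_n^2|a_n^0|^2\Big).
\end{gather*}
\end{enumerate}

\begin{Proposition}
\label{Core}
For $\nu$ small enough and $t_*=T/\eps^2$, we have on $[0,t_*]$
\begin{equation}
\label{goal}
\begin{gathered}
|P^*|+|V|\lesssim\eps,\qquad|\Omega-1|\lesssim\nu,\qquad\G\lessapprox\eps,\\
E(\omega^g)+\sup_t\|\eps r\omega^g\|_{L^2}\lessapprox\nu^{2\sigma}\eps .
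\end{gathered}
\end{equation}
Moreover $|P-P^*|\lesssim\eps^2\teps$, and
\begin{equation}
\label{ODE}
(P^*)'=-i\varkappa\big(P^*-\M_1(\omega^e)\big)-i\eps^3\bar g+\varkappa\,\mathcal R,\qquad\|\mathcal R\|_{L^2_t}\lessapprox\nu^{2\sigma}.
\end{equation}
\end{Proposition}

We argue by continuity, and assume that on $[0,t_*]$
\begin{equation}
\label{boot}
\begin{gathered}
|P^*|+|V|\leq\teps,\qquad|\Omega-1|\leq\nu^{1-\sigma},\qquad\G\leq\teps,\\
E(\omega^g)+\sup_t\|\eps r\omega^g\|_{L^2}\leq\eps .
\end{gathered}
\end{equation}
These inequalities are strict for $t_*=0$. The quantities involved are finite and continuous in $t_*$. For $\G$, this follows from \eqref{an}, \eqref{KJ} and from \eqref{poinc}, \eqref{moment} below applied to $\tilde\omega$, since $\nabla\tilde\omega$ and $b'\omega$ are in $L^2(Q)$. It is therefore enough to deduce the conclusions of the proposition from \eqref{boot}, with constants independent of $t_*$.

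\subsection{First consequences}

The maximum principle and the $L^1$ and $L^2$ estimates give
\begin{equation}
\label{bulk}
\|\omega^e\|_{L^\infty}\lesssim\eps^2,\quad\|\omega^e\|_{L^1(\F)}\lesssim1,\quad E(\omega^e)\lesssim\eps,\quad\|K*\omega^e\|_{L^\infty}\lesssim\eps .
\end{equation}
By Lemma \ref{Elem}(1), $\|r^{\eta-1}f\|_{L^2(Q)}\leq C_\eta\eps^{-\eta}\nu^{-1/2}E(f)$ for $0<\eta<1$. Hence
\begin{equation}
\label{hardy}
\|f/r\|_{L^2(Q)}+\|f|_{r=1}\|_{L^2_tL^2_\theta}+\Big\|\int_\F|f|r^{-2}dx\Big\|_{L^2_t}\lessapprox\nu^{-1/2}E(f).
\end{equation}
Ladyzhenskaya's inequality gives $\|f\|_{L^4(Q)}\lesssim\nu^{-1/4}E(f)$.

We extend $d_n$ and $V_n'$ by zero after $t_*$. We have
\[
\sup_{[0,t_*]}|d_n|^2\leq|a_n^0|^2+2\|d_n\|_{L^2_t}\|(\partial_t+in)d_n\|_{L^2_t}.
\]
For $t<0$, $(\partial_t+in)a_n^-$ has mass $O(|a_n^0|)$. Thus Lemma \ref{Layer} applies to both terms of \eqref{sharp}, and
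\begin{equation}
\label{sharpest}
\begin{gathered}
\|r^3\omega^\sharp\|_{L^2(Q)}\lesssim\nu^{-1/4}\teps,\qquad\|r^3\omega^\sharp\|_{L^{20/9}(Q)}\lesssim\nu^{-1}\teps,\\
\|K*\omega^\sharp\|_{L^p(Q)}\leq C_p\teps,\qquad
\sup_t\Big(\|r^3(r-1)\omega^\sharp\|_{L^2}^2+\sum_n|d_n|^2\Big)\lesssim\teps^2 .
\end{gathered}
\end{equation}
Since $(1+\varkappa)J(\omega^b)=a_1+\int(r^2-1)\omega_1^b\,dr$, we obtain $|J(\omega^b)|\lesssim\teps$. Therefore $|P-P^*|\lesssim\eps^2\teps$ and $|\ell|\lesssim\teps$.

By Lemmas \ref{Elem}(2) and \ref{Theta}, $|K*(\Theta_1+\Theta_2)|\lesssim\teps/r$. For $2<p<\infty$, the Hardy-Littlewood-Sobolev and H\"older inequalities give
\begin{equation}
\label{Kg}
\|K*\omega^g\|_{L^p(\R^2)}\leq C_p\,\eps^{-2/p}\|(1+\eps r)\omega^g\|_{L^2}.
\end{equation}
So $v$ is the sum of a field bounded by $C\teps$ and of a field whose norm in $L^p(Q)$ is at most $C_p\teps\eps^{-4/p}$. Taking $p$ large and interpolating, we obtain the following rule. If $\|f\|_{L^2(Q)}\leq A$, and $\|f\|_{L^{p_0}(Q)}\leq\nu^{-C}A$ for some fixed $p_0>2$ and $C$, then
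\begin{equation}
\label{rule}
\|vf\|_{L^2(Q)}\lessapprox\teps A,\qquad\|b'f\|_{L^2(Q)}\lessapprox\delta A .
\end{equation}

\subsection{The spin and the source terms}

The mode $0$ of $\omega$ is that of $\Theta_2+\omega^e+\omega^g$. By \eqref{hardy}, its trace on the circle has an $L^2_t$ norm $\lessapprox\nu^{-1/2}\teps^2/\eps$, which is less than $1$. Then \eqref{torque} gives
\begin{equation}
\label{spin}
\|\Omega'\|_{L^2_t}\lesssim\eps\nu,\qquad|\Omega-1|\lesssim\nu .
\end{equation}

We claim that
\begin{equation}
\label{source}
\|r^3\partial_t\omega^c\|_{L^2(Q)}+\|r^3F\|_{L^2(Q)}\lessapprox\nu^{\beta-1/4-3\sigma}\eps=\nu^{1/2+3\sigma}\eps .
\end{equation}
By Lemma \ref{Theta},
\begin{equation}
\label{omegac}
|\omega^c|\lesssim\delta\teps\,\fe,\qquad|\partial_t\omega^c|\lesssim(\delta|V'|+\teps|\Omega'|)\,\fe .
\end{equation}
Since $\|r^3\fe\|_{L^2}\lesssim\nu^{-1/4}$ and $\|V'\|_{L^2_t}\lesssim\G$, the term $\partial_t\omega^c$ contributes $O(\nu^{-1/4}\delta\teps)$. By \eqref{rule} and \eqref{sharpest},
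\[
\|r^3b'\omega^\sharp\|_{L^2(Q)}\lessapprox\nu^{-1/4}\delta\teps,\qquad\|r^3v\Theta_2\|_{L^2(Q)}\lessapprox\nu^{-1/4}\teps^3/\eps .
\]

It remains to consider $(v-b_1)\Theta_1$. The field $v-b_1$ vanishes for $r=1$, so that $|v-b_1|^2\leq\log r\int_1^r|\nabla(v-b_1)|^2r'dr'$ along each ray. This gives
\[
\|r^3(v-b_1)\Theta_1\|_{L^2(Q)}\lesssim\teps\,\big\|r^{-c/\sqrt\nu}\,\nabla(v-b_1)\big\|_{L^2(Q)}.
\]
Moreover $\nabla(v-b_1)=\nabla K*f-(\nabla K*f)(0)$ with $f:=\omega-\Theta_1$, and $|(\nabla K*f)(0)|\lesssim\int|f|r^{-2}dx$. We split $f$ according to \eqref{decomp}.
\begin{itemize}
\item For $\Theta_2+\omega^\sharp$ we use the boundedness of $\nabla K*$ in $L^2$. The contribution to the last norm is $O(\nu^{-1/4}\teps^2/\eps)$.
\item For $\omega^e+\omega^g$ we use Lemma \ref{Elem}(4) and \eqref{hardy} in $\{r<2\}$. The integration of the weight in $r$ gains a factor $\nu^{1/4}$, so the contribution is $\lessapprox\nu^{-1/4}\eps$. In $\{r>2\}$ the weight is smaller than any power of $\nu$.
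\end{itemize}
This proves \eqref{source}.

\subsection{The enstrophy of the remainder}

We multiply \eqref{eqg} by $\omega^g$. The transport term disappears, and
\[
\frac12\frac d{dt}\|\omega^g\|_{L^2}^2+\nu\|\nabla\omega^g\|_{L^2}^2=\int_\F\big(F\cdot\nabla\omega^g-\omega^g\partial_t\omega^c\big)\,dx-\Omega'\int_{r=1}\omega^g\,d\theta .
\]
By \eqref{hardy}, \eqref{spin} and \eqref{source}, the time integral of the right hand side is $\lessapprox\nu^{3\sigma}\eps E(\omega^g)$. Hence $E(\omega^g)\lessapprox\nu^{3\sigma}\eps$.

Next we multiply \eqref{eqg} by $r^2\omega^g$. The source terms obey the same bound, thanks to the weight in \eqref{source}. There are two new terms. The viscous one is at most $\nu\|r\nabla\omega^g\|_{L^2}^2+\nu\|\omega^g\|_{L^2}^2$. The other one is $\int(v\cdot x)|\omega^g|^2dx$, because $H\cdot x=0$. By \eqref{rule},
\[
\int_0^{t_*}\|v\omega^g\|_{L^2}\,dt\lessapprox\teps\,\eps^{-2}E(\omega^g).
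\]
We conclude that
\begin{equation}
\label{estg}
E(\omega^g)+\sup_t\|\eps r\omega^g\|_{L^2}\lessapprox\nu^{2\sigma}\eps .
\end{equation}

\subsection{The velocity of the disc}

Equation \eqref{KJ} takes the form \eqref{ODE}, with
\[
\mathcal R=i\varkappa J(\omega^b)+i\M_1(\omega^g+\omega^c)-\nu\,\tilde\omega_1|_{r=1}.
\]
By the Cauchy-Schwarz inequality and \eqref{estg}, $|\M_1(\omega^g)|+|\M_2(\omega^g)|\lessapprox\nu^{2\sigma}\eps$. By \eqref{omegac}, $|\M_n(\omega^c)|\lesssim\delta\teps$. By \eqref{hardy} and \eqref{omegac}, the last term of $\mathcal R$ is $O(\nu^{1/2})$ in $L^2_t$. This proves the bound on $\mathcal R$ in \eqref{ODE}.

The term $-i\varkappa P^*$ does not change $|P^*|$. We have $|P^*(0)|\lesssim\eps$, and $|\M_1(\omega^e)|+|\M_2(\omega^e)|\lesssim\eps$ by \eqref{bulk}. Integrating \eqref{ODE} over a time at most $T/\eps^2$ and using \eqref{an}, we get
\begin{equation}
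\label{estP}
|P^*|+|a_1|+|a_2|+|V|\lesssim\eps,\qquad\|(P^*)'\|_{L^2_t}\lesssim\eps^2 .
\end{equation}

\subsection{The slip induced by the remainder}

It remains to prove that $\G\lessapprox\eps$. Let $f$ be $\omega^e$ or $\omega^g$. We call a sequence $(x_n)$ \emph{small} if $(\sum_nx_n^2)^{1/2}\lessapprox\eps$. We write $\|f_n\|$ and $\|\nabla f_n\|$ for the norms in $L^2(Q)$ of $f_ne^{in\theta}$ and of its gradient. The sequence $\nu^{1/2}\|\nabla f_n\|$ is small.

Extend $f$ to $\R^2$ as in the proof of Lemma \ref{Elem}(1), and let $f^\flat$ be its mollification in $x$ at the scale $\nu^{1/2}$. Then
\[
\|\nabla f^\flat\|_{L^2(Q)}\lesssim\nu^{-1/2}\eps,\qquad\|f-f^\flat\|_{L^2(Q)}\lesssim\eps ,
\]
and both functions are polynomially bounded in $L^4(Q)$. We write $b'\cdot\nabla f=b'\cdot\nabla f^\flat+\div(b'(f-f^\flat))$. By \eqref{rule} and \eqref{source}, we obtain
\begin{equation}
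\label{Lf}
Lf=S+\div G,\qquad\|S\|_{L^2(Q)}\lessapprox\nu^{1/6}\eps,\qquad\|G\|_{L^2(Q)}\lessapprox\nu^{1/2}\eps ,
\end{equation}
with $G$ tangent to the circle. We denote by $G_n$ the mode $n$ of its polar components. The modes $n\geq1$ of $f$ satisfy the homogeneous Neumann condition.

The next lemma gains a factor $\nu^{1/2}$ over Poincar\'e's inequality. It expresses the mixing by the differential rotation.

\begin{Lemma}
\label{Damp}
If $|\phi_n(s)|\lesssim e^{-\max(1,n/3)s}$, then the sequence $n^{1/2}\big\|\int_0^\infty f_n\phi_n\,ds\big\|_{L^2_t}$ is small.
\end{Lemma}

\begin{proof}
For $f=\omega^e$, the Cauchy-Schwarz inequality gives
\[
\sum_nn\Big|\int f_n\phi_n\,ds\Big|^2\lesssim\sum_n\int|f_n|^2e^{-s/2}ds\lesssim\|f\|_{L^\infty}^2\lesssim\eps^4,
\]
and we integrate in time.

Let $f=\omega^g$ and $s_*:=\log(1/\eps)$. The part $s>s_*$ of the integral has an $L^2_t$ norm $O(\eps n^{-1}\|\nabla f_n\|)$, which is acceptable. For the other part, we extend $S$ and $G$ by zero after $t_*$, continue $f_n$ accordingly, and take the Laplace transform on the line $\Re\lambda=\eps^2$. Recall that $f(0)=0$. We apply Lemma \ref{Coer} with $Y=X$ and $\varphi=-s$. Since $\rho\geq k_0\geq\nu^{-1/3}$ and $\rho\geq n$, we get
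\[
\|e^{-s}\hat f_n\|_X\lesssim\nu^{-1}\big(\nu^{1/3}\|\hat S_n\|_{L^2(rdr)}+\|\hat G_n\|_{L^2(rdr)}\big).
\]
On the other hand $\rho^2\gtrsim(n/\nu)\big(|1+n^{-1}e^{2s}\Im\lambda|+\nu\big)$, so that
\[
\int_0^{s_*}\rho^{-2}ds\lesssim\frac\nu n\Big(s_*+\log\frac1\nu\Big)\lessapprox\frac\nu n .
\]
By the Cauchy-Schwarz inequality,
\[
n^{1/2}\Big|\int_0^{s_*}\hat f_n\phi_n\,ds\Big|\lessapprox\nu^{-1/6}\|\hat S_n\|_{L^2(rdr)}+\nu^{-1/2}\|\hat G_n\|_{L^2(rdr)}.
\]
We conclude by Plancherel's theorem and \eqref{Lf}, since $\eps^2t_*\leq T$.
\end{proof}

For $n\geq3$ we have $\M_n(f)=\int f_ne^{(2-n)s}ds$, to which the lemma applies. We also have
\begin{equation}
\label{poinc}
\|\M_n(f)\|_{L^2_t}\lesssim n^{-3/2}\|\nabla f_n\| .
\end{equation}
Hence the sequence $n^{1/2}\Lambda_n\|\M_n(f)\|_{L^2_t}$, $n\geq3$, is small.

We now test \eqref{Lf} with the harmonic function $z^{-n}$:
\begin{equation}
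\label{moment}
\M_n(f)'=-in\int_0^\infty f_ne^{-ns}ds-\nu nf_n|_{r=1}+\M_n(S)-\frac1{2\pi}\int_\F G\cdot\nabla z^{-n}dx .
\end{equation}
For $n\geq2$, the last three terms are bounded in $L^2_t$ by
\[
C\big(\nu n^{1/2}\|\nabla f_n\|+n^{-1/2}\|S_n\|+n^{1/2}\|G_n\|\big).
\]
After multiplication by $n^{1/2}/\Lambda_n$ this is a small sequence, because $n/\Lambda_n\leq\nu^{-1/2}$.

For $n=1$ we leave the whole transport term in divergence form. Its contribution is at most $C_\eta\|r^{\eta-1}b'f\|_{L^2(Q)}$ for every $\eta\in(0,1)$. By Lemma \ref{Elem}(1) and \eqref{rule}, it is therefore $\lessapprox\delta\nu^{-1/2}\eps\leq\eps$. The other terms are handled by \eqref{hardy} and \eqref{source}.

The first term in \eqref{moment} is covered by Lemma \ref{Damp} if $n\leq2$. If $n\geq3$, we add $in\M_n(f)$ to it, and use the lemma with $\phi_n=n(1-e^{-2s})e^{(2-n)s}$. We have thus shown that
\[
\|\M_1(f)'\|_{L^2_t}+\|\M_2(f)'\|_{L^2_t}\lessapprox\eps,
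\]
and that the sequence $n^{1/2}\Lambda_n^{-1}\|(\partial_t+in)\M_n(f)\|_{L^2_t}$, $n\geq3$, is small.

The remaining part $\omega^c$ of $\tilde\omega$ contains only modes $|n|\leq4$. By \eqref{source}, $\|\M_n(\omega^c)'\|_{L^2_t}\lesssim\eps$. For $n=3,4$, only $\Theta_2$ contributes, and \eqref{estP} gives $|\M_n(\omega^c)|\lesssim\eps^2$. Hence $\|\M_n(\omega^c)\|_{L^2_t}\lesssim\eps$ for these two modes.

In view of \eqref{an}, this bounds the terms $n\geq3$ of $\G$. With \eqref{estP}, it also gives $\|a_n'\|_{L^2_t}\lessapprox\eps$ for $n=1,2$. For these modes $d_n'+d_n=a_n'$ and $d_n(0)=a_n^0$, so that $\|d_n\|_{H^1(0,t_*)}\lessapprox\eps$. Finally $\sum_nn\Lambda_n^2|a_n^0|^2\lesssim\eps^2$. Therefore $\G\lessapprox\eps$.

Together with \eqref{spin}, \eqref{estg} and \eqref{estP}, this is \eqref{goal}. For $\nu$ small, \eqref{goal} is a strict improvement of \eqref{boot}. Proposition \ref{Core} is proved.

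\section{End of the proof of Theorem \ref{Main}}

We return to the physical scales, in the frame which translates with the disc. We set
\[
w^\nu(t,x):=\eps^{-2}\omega^e(t/\eps^2,x/\eps),\qquad\ell^\nu(t):=\eps^{-1}\ell(t/\eps^2),
\]
and we extend $w^\nu$ by zero for $|x|<\eps$. By \eqref{bulk}, $w^\nu$ is bounded in $L^\infty(0,T;L^1\cap L^\infty)$, and $\nu^{1/2}\nabla w^\nu$ is bounded in $L^2((0,T)\times\{|x|>\eps\})$. By Proposition \ref{Core}, $\ell^\nu$ is bounded and $\Omega\to1$ uniformly. The latter is the statement on the spin.

For $|x|>\eps$, the fluid velocity is $2\pi K+K*w^\nu+Z^\nu$, where $Z^\nu$ is obtained by rescaling
\[
Z:=(\Omega-1)H+K*(\Theta_1+\Theta_2)+K*\omega^\sharp+K*\omega^g .
\]
The $L^2$ norm of a velocity is invariant under this rescaling, so we estimate $Z$ in $L^2(1<r<R/\eps)$, uniformly in time.
\begin{itemize}
\item The first two terms are $O((\nu+\eps)/r)$. Their norm is $\lessapprox\nu+\eps$.
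\item We have $\M_n^*(\omega^\sharp)=d_n$. By Lemma \ref{Elem}(3) and \eqref{sharpest}, the third term has norm $O(\teps)$.
\item By H\"older's inequality, \eqref{Kg} with $p=4$ and \eqref{estg}, the last term has norm $\lessapprox\nu^{2\sigma}$.
\end{itemize}
Thus, for every $R>0$,
\begin{equation}
\label{Z}
\sup_{0\leq t\leq T}\|Z^\nu\|_{L^2(\eps<|x|<R)}\to0 .
\end{equation}

For $\phi\in C_c^\infty(\R^2)$, the Neumann condition gives
\begin{equation}
\label{weak}
\frac d{dt}\int w^\nu\phi=\int_{|x|>\eps}\Big(w^\nu\,(2\pi K+K*w^\nu+Z^\nu-\ell^\nu)-\nu\nabla w^\nu\Big)\cdot\nabla\phi .
\end{equation}
The right hand side is bounded in $L^2(0,T)$. Along a subsequence, $w^\nu$ therefore converges in the weak-$*$ topology of $L^\infty(\R^2)$, uniformly in $t$, to some $\tilde w\in L^\infty(0,T;L^1\cap L^\infty)$ with $\tilde w(0)=w_0$. The kernel $K$ is locally integrable and tends to $0$ at infinity. Hence $K*w^\nu\to K*\tilde w$ locally uniformly in $[0,T]\times\R^2$.

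We have $\eps^{-1}\M_1(\omega^e)=-i\,\overline{K*w^\nu}(0)$ and $\varkappa/\eps^2\to2\pi/m$. In the physical time, \eqref{ODE} is a linear differential equation for $P^*/\eps$ whose coefficients converge, with an error which tends to $0$ in $L^1(0,T)$. Moreover $(P-P^*)/\eps\to0$ uniformly. It follows that $\ell^\nu$ converges uniformly to the solution $\tilde\ell$ of
\[
m\tilde\ell'=mg+2\pi\big(\tilde\ell-(K*\tilde w)(0)\big)^\perp,\qquad\tilde\ell(0)=\ell_0 .
\]
We can now pass to the limit in \eqref{weak}, using \eqref{Z}. We get
\[
\partial_t\tilde w+\div\big((2\pi K+K*\tilde w-\tilde\ell)\,\tilde w\big)=0 .
\]

Let $h(t):=\int_0^t\tilde\ell$ and $w(t,x):=\tilde w(t,x-h(t))$. Then $(w,h)$ is a weak solution of \eqref{VW1}-\eqref{VW2}, and $h^\nu\to h$ in $C^1([0,T])$. The convergence of the fluid velocity follows from \eqref{Z} and from the uniform continuity of $K*w$ in $x$. By Section \ref{Prep}, the same conclusions hold for the original data. This completes the proof of Theorem \ref{Main}.

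\section{Appendix.}

\subsection{Proof of Proposition \ref{Vort}}

The vorticity equation is the curl of \eqref{NS1}. Since $u\in L^2_{loc}([0,\infty);L^\infty)$, an enstrophy estimate localized away from the disc propagates the weight $r^3$. In particular $\omega\in L^1$.

The extended velocity is continuous across the circle. Its curl is $\omega$ in $\F$ and $2\Omega$ in the disc, so $u=\Omega H+K*\omega$ in $\R^2$. Thus $K*\omega=\ell$ on the disc, which is \eqref{noslip}.

We absorb the gravity in the pressure, at the cost of the buoyancy force. On the circle the fluid has the acceleration of the solid, and $\Delta u=\nabla^\perp\omega$. The tangential component of the momentum equation therefore reads
\begin{equation}
\label{wall}
\ell'\cdot e_\theta+\Omega'=-\partial_\theta p+\nu\partial_r\omega\qquad\text{for }r=1 .
\end{equation}
Its mean is the first identity in \eqref{torque}.

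The traction on the disc is $-pe_r+\nu(\omega-2\Omega)e_\theta$. Its moment gives the second identity in \eqref{torque}. For its resultant, we write $-\int pe_r\,d\theta=-\int\partial_\theta p\,e_\theta\,d\theta$ and use \eqref{wall}. This yields
\[
(m\eps^{-2}-\pi)(\ell'-\eps^3g)=\nu\int_{r=1}(\omega-\partial_r\omega)\,e_\theta\,d\theta .
\]
Since $e_\theta=ie^{i\theta}$, this is \eqref{force}.

\subsection{Proof of Lemma \ref{Elem}}

(1) Let $\bar f$ be the mean of $f$ on $\{1<r<2\}$. We extend $f$ to the disc by adding to $\bar f$ a cut-off reflection of $f-\bar f$. This extension is bounded for the $L^2$ norm of $f$ and, separately, for that of $\nabla f$. We then use Hardy's inequality $\||x|^{\eta-1}f\|_{L^2}\leq C_\eta\|f\|_{\dot H^{1-\eta}(\R^2)}$ and interpolation.

(2) The polar components of the velocity are integrals of $f(r')\,dr'$ against kernels of modulus at most $(r'/r)^{|n|+1}$ for $r'<r$, and at most $(r/r')^{|n|-1}$ for $r'>r$. Both are at most $r'/r$.

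(3) Let $\Gamma$ be the vortex sheet on the circle which has mean zero and the same moments as $f$. Then $\|K*\Gamma\|_{L^2}^2\leq C\sum|\M_n(f)|^2/n$. Moreover $K*(f-\Gamma)=\nabla^\perp\psi$, where $\psi$ vanishes on the disc and has zero angular mean. Hardy's inequality near the circle and Poincar\'e's inequality in $\theta$ give $\|\psi/(r-1)\|_{L^2}\leq C\|\nabla\psi\|_{L^2}$. We conclude with $\|\nabla\psi\|_{L^2}^2=-\int_\F f\psi$.

(4) Let $\chi$ be a radial cut-off function, equal to $1$ for $r<5/2$ and to $0$ for $r>3$. The contribution of $(1-\chi)f$ is bounded pointwise by the last term. The operator $\nabla K*$ is bounded in $L^2$ and commutes with rotations. Hence $\nabla K*(\chi f)$ and its angular derivative are bounded in $L^2$ by $C\|f\|_{H^1(1<r<3)}$. The equations for the divergence and the curl then bound its radial derivative in $\{1<r<2\}$. The trace inequality ends the proof.

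\end{document}
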